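\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\M}{\mathfrak M}
\newcommand{\gt}{\mathfrak t}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[The Newstead--Ramanan conjectures]{The Newstead--Ramanan conjectures modulo rational equivalence}
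\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove that the vanishing conjectures of Newstead and Ramanan hold in the rational Chow ring, for every semisimple group. To recall them, let $C$ be a smooth complex projective curve of genus $g\ge2$. Let $M$ be the moduli space of stable rank two bundles on $C$ with fixed determinant of odd degree, and let $E$ be a universal bundle. For $z\in C$ put $\beta_z=c_2(\operatorname{End}E_z)$. The conjectures \cite{Ne} say that in rational cohomology
\begin{equation}\label{NR}
\beta_z^{\,g}=0,\qquad c_i(M)=0\quad\text{for } i>2g-2 .
\end{equation}
They were an early test of the Verlinde formulas. Thaddeus \cite{Th1} extracted the intersection numbers of $M$ from these formulas and deduced the first relation. In the residue formulas of Szenes \cite{Sz} and of Jeffrey and Kirwan \cite{JK}, this relation reflects the order of a pole.

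Intersection numbers see only a small part of the Chow ring. By \cite{MN}, the homologically trivial class $\beta_z-\beta_{z'}$ is nonzero in $\CH^2(M)_\Q$ unless $z-z'$ is torsion. Cohomological relations therefore need not lift. For instance, when $g=2$ the class $\beta_z$ is homologous to a multiple of $c_1(M)^2$ for every $z$, but it is rationally equivalent to that multiple for at most countably many $z$. We shall see that the relations \eqref{NR} do lift, and that in fact $\beta_{z_1}\cdots\beta_{z_g}=0$ for arbitrary points $z_j$.

In general, let $G$ be a connected semisimple group of rank $\ell$, with root system $\Phi$. Let $M$ be the stack of stable $G$-bundles of a given topological type. It is a smooth Deligne--Mumford stack of dimension $(g-1)(|\Phi|+\ell)$. A homogeneous invariant polynomial $p$ of positive degree on the Lie algebra defines a characteristic class $p(y)$ on $M\times C$, where $y$ denotes the coordinate on $C$. Its restriction to a closed point $z$ is a class $p(z)$ on $M$. A \emph{monomial} is a product
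\[
Z=p_1(y_1)\cdots p_k(y_k)\,q_1(z_1)\cdots q_m(z_m)\in\CH(M\times C^k)_\Q ,
\]
and its \emph{weight} is $w=\sum_v(\deg p_v-2)+\sum_j\deg q_j$.

\begin{thm}\label{main}
Let $Z$ be a monomial of weight $w$. In $\CH(M\times C^k)_\Q$ we have
\begin{enumerate}
\item[(i)] $Z=0$ if $w>(g-1)|\Phi|$;
\item[(ii)] $c_i(M)\,Z=0$ if $i+w/2>(g-1)|\Phi|$.
\end{enumerate}
\end{thm}

Taking $Z=1$ in (ii), we see that the top $(g-1)\ell$ Chern classes of $M$ are rationally equivalent to zero. By Serre duality, $T_M\oplus T_M^*$ has the $K$-class of $\bigoplus_z\operatorname{ad}E_z$, where $z$ runs over a canonical divisor. So (i) shows that the Pontryagin ring vanishes above codimension $(g-1)|\Phi|$. Pulling back from $G=\mathrm{PGL}_r$ gives both statements for stable vector bundles of rank $r$ with any fixed determinant, with the bound $r(r-1)(g-1)$. The parabolic version is Theorem \ref{parabolic}.

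The earlier results known to us all concern cohomology. In rank two, the first relation of \eqref{NR} is due to Kirwan \cite{Ki} and Thaddeus \cite{Th1}, and the second to Gieseker \cite{Gi}; see also \cite{Za}. For vector bundles of higher rank, the vanishing of the Pontryagin ring was proved by Earl and Kirwan \cite{EK} and by Jeffrey and Weitsman; see \cite{GW} for parabolic bundles. Lim, Moreira and Pi \cite{LMP} determined the top degree of the Chern filtration, which is the cohomological counterpart of (i) for coprime rank and degree. The vanishing of the top Chern classes was proved by Kiem and Li \cite{KL} in rank three. Teleman and Woodward \cite{TW2} proved it for all groups, whenever the moduli space is a compact orbifold. We have not found (ii) with $w>0$ in the literature, even in cohomology.

The proof uses neither the Verlinde formula nor Witten's formulas. It plays wall-crossing in the parabolic weights against the action of the affine Weyl group. We take this idea from the work on the Verlinde formula in \cite{BSz,TW2,ST}; compare also the periodicity argument of \cite{JK}. Our filtration is a version for cycles of the one in \cite{LMP}, and the final dimension count is modelled on \cite{EK}. The vanishing of the Chern classes comes from an identity for Dunkl operators, which equates a nonzero constant with a nilpotent operator.

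In \S\ref{abel} we filter the Chow ring by restricting to the maximal torus. In \S\ref{resi} we estimate the wall-crossing residues in this filtration. The central result is Theorem \ref{push}, proved in \S\ref{vanish}, and we deduce Theorem \ref{main} from it in \S\ref{appl}.

\section{Abelianization and Hecke operators}\label{abel}

\begin{notation}
Chow rings have rational coefficients. For the stacks below they are defined, in each codimension, on a sufficiently large open substack of finite type \cite{EG,Kr}. The letter $S$ always denotes a smooth projective variety, and $\pr_*$ denotes push-forward along a projection.

For the sake of an induction we allow $G$ to be any connected reductive group. Let $\ell$ be its rank and $\ell_0$ the dimension of its centre. Fix a maximal torus $T$ with cocharacter lattice $\Lambda$, and put $\gt=\Lambda\otimes\Q$. Let $B\supset T$ be the Borel subgroup containing the negative root subgroups. Write $Q$ for the coroot lattice, $W$ for the Weyl group, and $\Waff=W\ltimes Q$.

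Fix $\delta\in\Lambda/Q$, and let $\Bun$ be the stack of $G$-bundles of type $\delta$. Fix distinct points $x=x_1,x_2,\dots,x_n$ of $C$, with $n\ge2$. Let $\M$ be the stack of bundles in $\Bun$ equipped with a reduction to $B$ at each $x_j$. The reduction at $x_j$ has a $\gt$-valued first Chern class $t_j$, and the components of the $t_j$ generate $\CH(\M\times S)$ over $\CH(\Bun\times S)$. We put $t=t_1$, and for $\chi\in\gt^*$ we abbreviate $\chi(t)$ to $\chi$.
\end{notation}

\subsection{Restriction to the torus}
Let $A=\operatorname{Jac}(C)\otimes\Lambda$. Twisting by multiples of $x$ identifies the stack $\Bun_T^\nu$ of $T$-bundles of degree $\nu$ with $A\times BT$. The universal $T$-bundle then has first Chern class
\begin{equation}\label{xi}
\xi(y)=t+\eta(y)+\nu\,[x],
\end{equation}
where $\eta(y)$ is the Poincar\'e class on $A\times C$, normalized along $0$ and $x$.

Let $\nu\in\delta+Q$, and let $b=(B,B_2,\dots,B_n)$ be a tuple of Borel subgroups containing $T$. These data define a map $\Bun_T^\nu\to\M$. Pulling back along all of these maps gives a ring homomorphism $\res$. For $X\in\CH(\M\times S)$ and each $b$, the restriction $\res X$ is a function of $\nu$ with values in $\CH(A\times S)\otimes\Sym\gt^*$.

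Denote by $H(S)$ the ring of those functions which are polynomial in $\nu$. By \cite{DM}, $\CH(A\times S)$ is the direct sum of subspaces on which $[m]^*$ acts by $m^j$ for all $m$, where $j\ge0$. We give the $j$th subspace degree $j$, and we give $t$ and $\nu$ degree one. Let $H_e(S)$ consist of the elements of degree at most $e$. Define
\[
F_e=\{X\in\CH(\M\times S)\mid \res X\in H_e(S)\text{ for every }b\}.
\]
Thus $F_e=\ker(\res)$ for $e<0$. We have $F_eF_{e'}\subset F_{e+e'}$, and the filtration is preserved by pull-back and push-forward in $S$. By \eqref{xi}, the classes $p(y)$ and $p(z)$ lie in $F_{\deg p}$, and the components of the $t_j$ lie in $F_1$.

\subsection{Hecke operators}
Each simple affine root gives a $\Pro^1$-bundle $\pi_i:\M\to\M_i$, where $\M_i$ is the stack of torsors with the corresponding parahoric structure at $x$. If $\al_i$ is the linear part of this root, then $c_1(T_{\pi_i})=\al_i$. Put
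\[
\partial_i=\pi_i^*\pi_{i*},\qquad s_i=1-\al_i\partial_i .
\]
Every class can be written uniquely as $X'+\al_iX''$ with $X'$ and $X''$ pulled back from $\M_i\times S$, and $\al_i^2$ is also such a pull-back. The operator $s_i$ changes the sign of $X''$, so it is a ring automorphism.

The group $\Waff$ acts on pairs consisting of a $T$-bundle and a tuple $b$. Here $W$ acts by conjugation and $Q$ by twisting at $x$. On functions, $\mu\in Q$ therefore acts by the shift $\tau_\mu$ of the variable $\nu$. Over $\Bun_T^\nu$, the $\Pro^1$-bundle $\pi_i$ is split. Its two sections are given by a pair and by the image of that pair under the $i$th simple reflection. Hence $\res$ intertwines $s_i$ with this reflection, and it intertwines $\partial_i$ with $(1-s_i)/\al_i$.

\begin{lem}\label{hecke}
For each root $\al$ there is a product $U$ of an even number of the $s_i$ which induces $\tau_{\al^\vee}$, and which satisfies
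\begin{equation}\label{U}
UX=X+\al X',\qquad \operatorname{codim}X'=\operatorname{codim}X-1 ,
\end{equation}
for every homogeneous $X$. Every class lies in some $F_e$. If $X\in F_e$, then $s_iX\in F_e$, $\partial_iX\in F_{e-1}$ and $X'\in F_{e-2}$.
\end{lem}

\begin{proof}
The translation is the product of the reflections in two affine roots with linear part $\al$. Write each of these reflections as $ws_iw^{-1}$, with $w$ a word in the simple reflections. The corresponding operator is $1\pm\al\, w\partial_iw^{-1}$, and \eqref{U} follows.

By induction on the codimension, the difference of $\res X$ along any coroot is polynomial in $\nu$. Hence so is $\res X$. For the last statement, note that $\Waff$ preserves the degree and that $\tau_\mu-1$ lowers it. Multiplication by a root is injective and raises the degree by exactly one.
\end{proof}

\subsection{Tautological classes}
For vector bundles, the next lemma is closely related to the results of \cite{Be,HP}, which refine the generation theorem of Atiyah and Bott \cite{AB}.

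\begin{lem}\label{taut}
Let $G$ be semisimple. Modulo $\ker(\res)$, every class on $\Bun\times S$ is a linear combination of classes
\begin{equation}\label{standard}
\pr_*\bigl(\gamma\cdot p_1(y_1)\cdots p_k(y_k)\bigr),\qquad \gamma\in\CH(C^k\times S),
\end{equation}
where $k\ge0$ and the $p_v$ are homogeneous invariants of degree at least two.
\end{lem}

\begin{proof}
Since $Q$ spans $\gt$, the ring $H(S)$ is graded by the degree. It is spanned by the elements
\begin{equation}\label{span}
\pr_*\bigl(\gamma\cdot P(\xi(y_1),\dots,\xi(y_k))\bigr)
\end{equation}
with $P$ a homogeneous polynomial, and such an element has degree $\deg P$. Indeed, $t=\pr_*([x]\xi(y))$ and $\nu=\pr_*\xi(y)$, and then \eqref{xi} expresses $\eta(y)$. It remains to write every class on $A\times S$ as a push-forward of polynomials in the $\eta(y_v)$, with coefficients in $\CH(C^k\times S)$. This follows from Fourier inversion \cite{DM}, because the dual of $A$ is covered by $C^{g\ell}$ through the Abel--Jacobi map.

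For $\mu\in Q$, let $\tau_{\mu,y}:H(S)\to H(C\times S)$ be induced by twisting a $T$-bundle by $\mu\cdot y$, where $y$ is a moving point. In \eqref{span} it replaces $\xi(y_v)$ by $\xi(y_v)+\mu[y_v=y]$. Thus, on any given element, $\tau_{m\mu,y}$ is polynomial in $m$. Its derivative $D_{\mu,y}$ at $m=0$ is consequently a finite linear combination of the $\tau_{m\mu,y}$. For dual bases $\mu_a\in Q$ and $\chi_a\in\gt^*$, put
\[
\mathsf N=\sum_a\pr_*\circ\,\chi_a(\xi(y))\,D_{\mu_a,y}.
\]
By Euler's identity, $\mathsf N$ multiplies \eqref{span} by $\deg P$. So $\mathsf N$ is the grading operator.

The Hecke operators can be constructed equally well at the moving point $y$. They then act on the Chow ring of the flag bundle over $\Bun\times C\times S$, and a suitable product of them induces $\tau_{\mu,y}$. For $X\in\CH^j(\Bun\times S)$, it follows that $\tau_{\mu,y}\res X$ is a polynomial in $\xi(y)$ with coefficients in $\res\CH(\Bun\times C\times S)$. Therefore
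\[
\mathsf N\res X=\sum_p\pr_*\bigl(p(\xi(y))\res X_p\bigr).
\]
Here the $p$ are homogeneous polynomials of positive degree, and $X_p$ is a class on $\Bun\times C\times S$ of codimension $j+1-\deg p$.

The left side and all the $\res X_p$ are $W$-invariant. After averaging, we may assume that the $p$ are invariant. Then $\deg p\ge2$, so $X_p$ has codimension less than $j$. By induction on $j$, the element $\mathsf N\res X$ lies in the span of the restrictions of the classes \eqref{standard}. This span is stable under $\mathsf N$, so it contains every component of $\res X$ of positive degree. The component of degree zero comes from $S$.
\end{proof}

\section{Residue formulas}\label{resi}

\subsection{Parabolic moduli spaces}
Let $\la=(\la_1,\dots,\la_n)$ be rational weights in the open fundamental alcove. If $L\supset T$ is a Levi subgroup, then a tuple $b$ and a topological type for $L$ determine a map $\iota:\M_L\to\M$ and weights for $L$. We denote these weights by $\la$ again. We use the following standard facts on parabolic and parahoric bundles; see \cite{TW1,BS,He} and \cite[\S8]{AHH}.

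\begin{enumerate}
\item The $\la$-semistable locus $\M^\la$ is an open substack of finite type with a proper good moduli space. If $\la_1$ lies in the interior of the $i$th facet of the alcove, the same holds with $\M_i$ in place of $\M$.
\item A closed point of the semistable locus is induced from a stable bundle for a Levi subgroup $L$. Its parabolic degree is zero for every character of $L$ which is trivial on $Z(G)^\circ$. The identity component of its automorphism group is $Z(L)^\circ$.
\item For $\la'$ near $\la$, the $\la'$-semistable locus is obtained from the $\la$-semistable locus by geometric invariant theory relative to the good moduli space, using the line bundle attached to $\la'-\la$. At a facet, one first pulls back by $\pi_i$.
\end{enumerate}

When $L$ is a maximal proper Levi subgroup, the degree condition in (2) defines a hyperplane in the space of weights. We call it a \emph{wall}. The walls are locally finite, and we call $\la$ \emph{generic} if it lies on none of them. The equation of a wall involves every $\la_j$. Since $n\ge2$, no wall contains the locus where $\la_1$ lies on a facet. This is our reason for using more than one marked point.

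For generic $\la$, let $M^\la$ parametrize the points of $\M^\la$ together with a trivialization at $x$ of the associated $G/[G,G]$-bundle. This is a smooth proper Deligne--Mumford stack of dimension
\[
d=(g-1)\dim G+n|\Phi^+|+\ell_0 .
\]
Let $\mathbb T$ be the tangent complex of $\M$. Its total Chern class restricts to that of $M^\la$. Define maps from $\CH(\M\times S)$ to $\CH(S)$ by
\[
J_\la(X)=\pr_*\bigl(X|_{M^\la\times S}\bigr),\qquad I_\la(X)=J_\la\bigl(c(\mathbb T)X\bigr).
\]

\begin{lem}\label{facet}
For each simple affine root there is a generic $\la$ such that, for all $X$,
\[
J_\la(s_iX)=-J_\la(X),\qquad I_\la(s_iX-X)=-I_\la(\partial_iX).
\]
\end{lem}

\begin{proof}
Choose weights lying on no wall, with $\la_1$ in the interior of the $i$th facet, and let $\la$ be close to them. By (1)--(3), $\pi_i$ makes $M^\la$ a $\Pro^1$-bundle over a smooth proper Deligne--Mumford stack. The class $X+s_iX$ is a pull-back, which gives the first identity.

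The total Chern class of $M^\la$ is $1+\al_i$ times a pull-back. So $I_\la(Y)=0$ whenever $\partial_i((1+\al_i)Y)=0$. Put $\sigma=s_i+\partial_i$. Then $\partial_i((1+\al_i)Y)=(1+\sigma)Y$. Moreover $\sigma^2=1$, because $s_i\partial_i=\partial_i=-\partial_is_i$ and $\partial_i^2=0$. Taking $Y=\sigma X-X$ gives the second identity.
\end{proof}

\subsection{Crossing a wall}
Let $\la^0$ lie on exactly one wall, and let $\la^\pm$ be nearby generic weights on its two sides. By (2), the closed points which are not stable come from finitely many maps $\iota:\M_L\to\M$. In each case $L$ is a maximal proper Levi subgroup, and $\la^0$ is generic for $L$.

Choose a cocharacter $\zeta$ which is central in $L$ but not in $G$. It defines an action $B\Gm\times\M_L\to\M_L$. Pulling back along $\iota$ and then along this action turns a class $X$ into a polynomial $X(u)$, where $u$ generates $\CH(B\Gm)$.

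Let $\cN=\bigoplus_{m\neq0}\cN_m$ be the normal complex of $\iota$, decomposed by the weights of $\zeta$. By (2), it is a vector bundle on $\M_L^{\la^0}$. Its rank is $\rho=d-d_L+1$, where $d_L$ is the dimension of $M_L^{\la^0}$. Let $\Eu(u)$ and $c(u)$ be its equivariant Euler class and total Chern class. We expand all quotients in powers of $u^{-1}$, and $\Res$ denotes the coefficient of $u^{-1}$.

\begin{prop}\label{wall}
The differences $J_{\la^+}(X)-J_{\la^-}(X)$ and $I_{\la^+}(X)-I_{\la^-}(X)$ are finite linear combinations of terms of the form
\[
\Res_u J^L_{\la^0}\Bigl(\frac{X(u)}{\Eu(u)}\Bigr)
\qquad\text{and}\qquad
\Res_u I^L_{\la^0}\Bigl(\frac{X(u)\,c(u)}{\Eu(u)}\Bigr),
\]
respectively.
\end{prop}

\begin{proof}
This is the usual master space argument \cite{Th2}; for $\mathrm{SL}_r$ compare \cite{ST}. Let $\cL$ be the line bundle attached to $\la^+-\la^-$. Form $\Pro(\mathcal O\oplus\cL)$ over the $\la^0$-semistable locus, including the trivialization at $x$ as above. Take its semistable locus, relative to the good moduli space, for the linearization midway between the two sections.

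The positive-dimensional stabilizers are one-dimensional and act nontrivially on $\cL$. So this locus is a smooth proper Deligne--Mumford stack. The fixed components of the fibrewise $\Gm$-action are the divisors $M^{\la^\pm}$ and, up to finite gerbes, the stacks $M_L^{\la^0}$. The latter have normal bundle $\cN$.

Apply the localization formula \cite{Kr} to the push-forward of $X$ to $S$, and take the coefficient of $u^{-1}$. This gives the formula for $J$. The formula for $I$ follows from it, since $c(\mathbb T)(u)=c(\mathbb T_L)\,c(u)$.
\end{proof}

Say that a series $\sum_jY_ju^j$ with coefficients in $\CH(\M_L\times S)$ has \emph{order at most $e$} if $Y_j\in F_{e-j}$ for all $j$. Orders add under multiplication, and the residue of such a series lies in $F_{e+1}$.

\begin{lem}\label{order}
If $X\in F_e$, then $X(u)$ has order at most $e$. The series $1/\Eu(u)$ and $c(u)/\Eu(u)$ are the restrictions of series on $\M_L$ of order at most $-\rho$ and $0$, respectively.
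\end{lem}

\begin{proof}
The map $\iota$ is compatible with restriction to the torus, and there the action replaces $t$ by $t+u\zeta$. This proves the first claim.

Let $\cL_\al$ be the line bundle associated with a root $\al$. On the torus, the class of $\cN_m$ is a sum over the roots with $\al(\zeta)=m$. Each root contributes $-R\Gamma(C,\cL_\al)$, together with the fibres of $\cL_\al$ at some of the marked points. By Grothendieck--Riemann--Roch, $\ch_k\cN_m\in F_{k+1}$, and for $k\ge1$
\begin{equation}\label{top}
\res\ch_k\cN_m\equiv-\sum_{\al(\zeta)=m}\frac{\pr_*\,\al(\xi(y))^{k+1}}{(k+1)!}\pmod{H_k}.
\end{equation}

Up to a nonzero constant,
\[
\frac1{\Eu(u)}=u^{-\rho}\exp\sum_{k\ge1}(-1)^k(k-1)!\,u^{-k}\sum_m m^{-k}\ch_k\cN_m .
\]
In the inner sum, the leading terms \eqref{top} for $\al$ and $-\al$ cancel. So the inner sum lies in $F_k$, and the exponential has order at most $0$.

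Finally,
\[
\frac{c(u)}{\Eu(u)}=\exp\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\sum_{m}\sum_{k\ge0}\binom{-j}{k}k!\,\frac{\ch_k\cN_m}{(mu)^{j+k}} ,
\]
and each term in the exponent has order at most $1-j\le0$.
\end{proof}

\section{Vanishing of push-forwards}\label{vanish}

Put $h=(g-1)\ell+\ell_0$.

\begin{thm}\label{push}
For every reductive $G$, every generic $\la$ and every $S$,
\begin{enumerate}
\item[(a)] $J_\la(F_e)=0$ if $e<d+h$;
\item[(b)] $I_\la(F_e)=0$ if $e<2h$.
\end{enumerate}
\end{thm}

We argue by induction on the semisimple rank. If $G$ is a torus, then $M^\la=A$, $d=h=g\ell$ and $I_\la=J_\la$. Push-forward from $A\times S$ to $S$ satisfies $\pr_*[m]^*=m^{2g\ell}\pr_*$. It therefore kills all classes of degree less than $2g\ell$, as required.

Now suppose that $G$ is not a torus, and that the theorem holds for its proper Levi subgroups. For a maximal one we have $h_L=h+1$.

\subsection{Proof of (a)}
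It suffices to treat $e=d+h-1$. Let $X\in F_{e+1}$. By Lemma \ref{order}, the residue of $X(u)/\Eu(u)$ lies in $F_{e+2-\rho}$, and
\[
e+2-\rho=d_L+h<d_L+h_L .
\]
So all the terms in Proposition \ref{wall} vanish, and on $F_{e+1}$ the map $J=J_\la$ does not depend on $\la$. By Lemma \ref{facet}, $Js_i=-J$ on $F_{e+1}$ for \emph{every} $i$.

Fix a simple root $\al=\al_1$ and the operator $U$ of Lemma \ref{hecke}. Then $JU=J$ on $F_{e+1}$. Let $\kappa$ be the sum of the squares of the roots, and put $f=\pr_*\kappa(y)\in F_2$. This is a divisor class on $\M$, so \eqref{U} gives $Uf=f+c\al$ with $c\in\Q$. By \eqref{xi}, the part of $\res f$ which depends on $\nu$ is $2\kappa(t,\nu)$. Hence $c\ne0$. We also have $U\al=\al$.

We claim that for homogeneous $X\in F_a$,
\begin{equation}\label{claim}
J(\al^pf^qX)=0\qquad\text{if } p\ge1,\ q\ge0,\ p+2q+a\le e .
\end{equation}
We use induction on the codimension of $X$ and, for fixed $X$, on $q$. Apply $JU=J$ to the class $\al^{p-1}f^{q+1}X\in F_{e+1}$. This gives
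\[
J\Bigl(\al^{p-1}\bigl((f+c\al)^{q+1}-f^{q+1}\bigr)X\Bigr)+J\Bigl(\al^p(f+c\al)^{q+1}X'\Bigr)=0 .
\]
The second term vanishes by induction, because $X'\in F_{a-2}$ has smaller codimension. The first term equals $(q+1)c\,J(\al^pf^qX)$ plus terms of the form \eqref{claim} with smaller $q$. This proves the claim.

For $X\in F_e$ we have $\partial_1X\in F_{e-1}$, and so
\[
2J(X)=J(X-s_1X)=J(\al\,\partial_1X)=0 .\qquad\qed
\]

\subsection{Proof of (b)}
By (a), $J_\la$ kills the ideal $\ker(\res)$, and hence so does $I_\la$. We may therefore identify classes with their restrictions to the torus.

Suppose that (b) fails for some $S$. Let $e$ be the smallest integer such that $I_\la(F_e)\ne0$ for some generic $\la$. Then $0\le e<2h$. For $Y\in F_{e+1}$, the residue of $Y(u)c(u)/\Eu(u)$ lies in $F_{e+2}$ by Lemma \ref{order}, and $e+2<2h_L$. So $I=I_\la$ does not depend on $\la$ on $F_{e+1}$. Lemma \ref{facet} now gives, for every $i$,
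\begin{equation}\label{refl}
I(s_iY-Y)=-I(\partial_iY),\qquad Y\in F_{e+1}.
\end{equation}
Since $I$ kills $F_{e-1}$, it is in particular $\Waff$-invariant on $F_e$.

For an affine root $\beta$ with linear part $\al$, put $\partial_\beta=(1-s_\beta)/\al$. Up to sign this operator is conjugate to some $\partial_i$, so it maps $F_{e+1}$ to $F_e$. The reflections $s_\beta$ and $s_\al$ differ by a translation. Thus $(s_\beta-s_\al)Y\in F_e$, and
\[
\partial_\beta Y\equiv\partial_\al Y\pmod{F_{e-1}}.
\]

Let $w=s_{i_k}\cdots s_{i_1}$ be a reduced word. Put $w_j=s_{i_{j-1}}\cdots s_{i_1}$, and let $\beta_j$ be the image of the $i_j$th simple affine root under $w_j^{-1}$. Then $wY-Y=\sum_j(s_{i_j}-1)w_jY$ and $\partial_{i_j}w_j=w_j\partial_{\beta_j}$. By \eqref{refl} and the invariance of $I$ on $F_e$,
\[
I(wY-Y)=-\sum_jI(\partial_{\beta_j}Y).
\]
The $\beta_j$ are exactly the positive affine roots which $w$ makes negative.

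Let $\mu\in Q$ be dominant, and take $w=\tau_{\varepsilon\mu}$. For a suitable sign $\varepsilon$, independent of $\mu$, the linear parts of the $\beta_j$ are the positive roots $\al$, each occurring $\al(\mu)$ times. Let $D_\mu$ be the derivative in the variable $\nu$ along $\mu$. As $D_\mu=\log\tau_\mu$ is a finite sum on each element, it preserves the image of $\res$. Also $(\tau_{\varepsilon\mu}-1)Y\equiv\varepsilon D_\mu Y$ modulo $F_{e-1}$. We conclude that $I$ kills the image of a Dunkl operator:
\begin{equation}\label{dunkl}
I\Bigl(\varepsilon D_\mu Y+\sum_{\al>0}\al(\mu)\,\partial_\al Y\Bigr)=0,\qquad Y\in F_{e+1}.
\end{equation}
By linearity this holds for all $\mu\in Q\otimes\Q$.

Let $\mu_a$ be a basis of $Q\otimes\Q$, and let $\chi_a$ be the dual basis of the span of the roots. For $X\in F_e$, apply \eqref{dunkl} with $\mu=\mu_a$ and $Y=\chi_aX$, and sum over $a$. We have $\sum_a\al(\mu_a)\chi_a=\al$ and $\partial_\al(\al X)=X+s_\al X$. The result is
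\[
\varepsilon\,I(\mathsf EX)=-|\Phi|\,I(X),\qquad\text{where }\ \mathsf E=\sum_a\chi_a(t)D_{\mu_a}.
\]
The operator $\mathsf E$ preserves $F_e$ and lowers the degree in $\nu$, so it is nilpotent on $F_e$. Since $|\Phi|\neq0$, iterating the identity gives $I(X)=0$ for all $X\in F_e$. This contradicts the choice of $e$. \qed

\section{Chern and Pontryagin classes of moduli spaces}\label{appl}

From now on $G$ is semisimple, so $M^\la=\M^\la$ and $h=(g-1)\ell$. We allow monomials to contain factors $\chi(t_j)$ as well, each of weight one. A monomial $Z$ of weight $w$ on $\M\times C^k$ has codimension $D=2k+w$, and it lies in $F_D$.

\begin{thm}\label{parabolic}
Let $\la$ be generic, let $d=\dim M^\la$, and let $Z$ be a monomial of weight $w$. In $\CH(M^\la\times C^k)$ we have
\begin{enumerate}
\item[(i)] $Z=0$ if $w>d-(g-1)\ell$;
\item[(ii)] $c_i(M^\la)\,Z=0$ if $i+w/2>d-(g-1)\ell$.
\end{enumerate}
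\end{thm}

\begin{proof}
We first show that the classes in question have zero push-forward to $C^k$. Suppose that $J_\la(Z)\neq0$. Then $D\ge d+h$ by Theorem \ref{push}(a). The class $J_\la(Z)$ has codimension $D-d$ on $C^k$, so $D-d\le k$. Hence
\[
w=D-2k\le2d-D\le d-h .
\]
Suppose that $J_\la(c_i(\mathbb T)Z)\neq0$. This class is a homogeneous component of $I_\la(Z)$, so $D\ge2h$ by Theorem \ref{push}(b). We also have $i+D-d\le k$. Hence
\[
i+w/2=i+D/2-k\le d-D/2\le d-h .
\]

Now let $Y$ be the class $Z$ in case (i), or $c_i(\mathbb T)Z$ in case (ii). Multiplying $Z$ by another monomial $Z'$ in new variables does not decrease its weight. So we have shown that $J_\la(YZ')=0$ for every such $Z'$.

Choose a generically finite surjection $\varphi:S\to M^\la$ from a smooth projective variety. Extend the class of its graph to a class $\Gamma$ on $\M\times S$. Then
\[
J_\la(Y\,\Gamma)=\varphi^*Y\in\CH(C^k\times S).
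\]
The class $\Gamma$ is a polynomial in the $t_j$ with coefficients in $\CH(\Bun\times S)$. By Lemma \ref{taut}, it is congruent modulo $\ker(\res)$ to a linear combination of classes $\pr_*(\gamma Z')$, where $Z'$ is a monomial and $\gamma\in\CH(C^{k'}\times S)$.

The ideal $\ker(\res)$ contributes nothing, by Theorem \ref{push}(a). Each remaining term contributes $\pr_*(\gamma\,J_\la(YZ'))=0$. Thus $\varphi^*Y=0$. With rational coefficients $\varphi^*$ is injective, so $Y$ vanishes on $M^\la\times C^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n=2$, and take $\la$ generic and close to zero. A stable bundle with arbitrary flags is then $\la$-stable. So the bundle $\pi:\mathrm{Fl}\to M$ of pairs of flags is an open substack of $M^\la$. Its fibres have dimension $|\Phi|$, and
\[
d-(g-1)\ell=(g-1)|\Phi|+|\Phi| .
\]
The top Chern class $\Delta$ of $T_\pi$ is a monomial of weight $|\Phi|$, and $\pi_*\Delta=|W|^2$. The lower Chern classes of $T_\pi$ push forward to zero. Therefore
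\[
\pi_*(\Delta Z)=|W|^2Z,\qquad
\pi_*\bigl(c_{i+|\Phi|}(\mathrm{Fl})\,Z\bigr)=|W|^2c_i(M)\,Z .
\]
Under the hypotheses of (i) and (ii) respectively, the left sides vanish by Theorem \ref{parabolic}.
\end{proof}

\begin{rem}
For vector bundles of coprime rank and degree, the bound in (i) is already sharp in cohomology \cite{EK}. In rank two the same is true of the bound on the Chern classes, since $c_{2g-2}(M)\neq0$ \cite{Za,EK}. We do not address the sharpness of (ii) in general, and our argument says nothing about torsion in the integral Chow ring.
\end{rem}

\begin{thebibliography}{AHH}

\bibitem[AHH]{AHH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[AB]{AB} M. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem[BS]{BS} V. Balaji and C. S. Seshadri, \emph{Moduli of parahoric $\mathcal G$-torsors on a compact Riemann surface}, J. Algebraic Geom. 24 (2015).

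\bibitem[Be]{Be} A. Beauville, \emph{Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels}, in Geometry and Analysis (Bombay, 1992), Tata Institute, 1995.

\bibitem[BSz]{BSz} A. Bertram and A. Szenes, \emph{Hilbert polynomials of moduli spaces of rank 2 vector bundles II}, Topology 32 (1993).

\bibitem[DM]{DM} C. Deninger and J. Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991).

\bibitem[EK]{EK} R. Earl and F. Kirwan, \emph{The Pontryagin rings of moduli spaces of arbitrary rank holomorphic bundles over a Riemann surface}, J. London Math. Soc. 60 (1999).

\bibitem[EG]{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem[GW]{GW} E. A. Gamse and J. Weitsman, \emph{Geometry of the intersection ring and vanishing relations in the cohomology of the moduli space of parabolic bundles on a curve}, arXiv:1502.00678.

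\bibitem[Gi]{Gi} D. Gieseker, \emph{A degeneration of the moduli space of stable bundles}, J. Differential Geom. 19 (1984).

\bibitem[He]{He} J. Heinloth, \emph{Hilbert--Mumford stability on algebraic stacks and applications to $\mathcal G$-bundles on curves}, arXiv:1609.06058.

\bibitem[HP]{HP} V. Hoskins and S. Pepin Lehalleur, \emph{A formula for the Voevodsky motive of the moduli stack of vector bundles on a curve}, Geom. Topol. 25 (2021).

\bibitem[JK]{JK} L. Jeffrey and F. Kirwan, \emph{Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface}, Ann. of Math. 148 (1998).

\bibitem[KL]{KL} Y.-H. Kiem and J. Li, \emph{Vanishing of the top Chern classes of the moduli of vector bundles}, arXiv:math/0403033.

\bibitem[Ki]{Ki} F. Kirwan, \emph{The cohomology rings of moduli spaces of bundles over Riemann surfaces}, J. Amer. Math. Soc. 5 (1992).

\bibitem[Kr]{Kr} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).

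\bibitem[LMP]{LMP} W. Lim, M. Moreira and W. Pi, \emph{On the Chern filtration for the moduli of bundles on curves}, arXiv:2410.24008.

\bibitem[MN]{MN} D. Mumford and P. Newstead, \emph{Periods of a moduli space of bundles on curves}, Amer. J. Math. 90 (1968).

\bibitem[Ne]{Ne} P. Newstead, \emph{Characteristic classes of stable bundles of rank 2 over an algebraic curve}, Trans. Amer. Math. Soc. 169 (1972).

\bibitem[Sz]{Sz} A. Szenes, \emph{The combinatorics of the Verlinde formulas}, in Vector Bundles in Algebraic Geometry (Durham, 1993), Cambridge University Press, 1995.

\bibitem[ST]{ST} A. Szenes and O. Trapeznikova, \emph{The parabolic Verlinde formula: iterated residues and wall-crossings}, arXiv:2112.15149.

\bibitem[TW1]{TW1} C. Teleman and C. Woodward, \emph{Parabolic bundles, products of conjugacy classes and Gromov--Witten invariants}, Ann. Inst. Fourier 53 (2003).

\bibitem[TW2]{TW2} C. Teleman and C. Woodward, \emph{The index formula for the moduli of $G$-bundles on a curve}, Ann. of Math. 170 (2009).

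\bibitem[Th1]{Th1} M. Thaddeus, \emph{Conformal field theory and the cohomology of the moduli space of stable bundles}, J. Differential Geom. 35 (1992).

\bibitem[Th2]{Th2} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\bibitem[Za]{Za} D. Zagier, \emph{On the cohomology of moduli spaces of rank two vector bundles over curves}, in The Moduli Space of Curves, Progr. Math. 129, Birkh\"auser, 1995.

\end{thebibliography}

\end{document}
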